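\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{thmintro}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{quest}[lemma]{Question}

\newcommand{\LL}{\mathrm L}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\BigSet}{\mathrm{Big}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\nest}{\sqsubseteq}
\newcommand{\pnest}{\sqsubset}
\newcommand{\trans}{\pitchfork}

\title[Prime von Neumann algebras for mapping class groups]{Prime von Neumann Algebras for Mapping Class Groups and Many Hierarchically Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the von Neumann algebra of the mapping class group of a surface of genus at least three is a prime $\mathrm{II}_1$ factor. More generally, primeness holds for every ICC subgroup of a hierarchically hyperbolic group that has unbounded orbits in the top-level hyperbolic space. We also prove that the von Neumann algebra of a mapping class group determines the complexity of the surface, so that closed surfaces of different genera give non-isomorphic algebras. For this we assign to each subalgebra a support, which is a set of curves on the surface.
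\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A $\mathrm{II}_1$ factor is \emph{prime} if it is not a tensor product of two $\mathrm{II}_1$ factors. Ge showed that free group factors are prime \cite{Ge}. Ozawa extended this to hyperbolic groups with infinite conjugacy classes (ICC), by proving that every diffuse subalgebra of their factors has amenable commutant \cite{Oza}. That stronger property fails for mapping class groups, where Dehn twists have large centralisers.

Chifan, Kida and Pant nevertheless proved primeness for mapping class groups in genus at most two, and for most Torelli groups and Johnson kernels in those genera \cite{CKP}. Their method uses a description of these groups as iterated extensions, and it leaves out genus three and above. To our knowledge that case has remained open. Horbez, Huang and L\'ecureux showed that mapping class groups are properly proximal \cite{HHL}, but this property is shared by many direct products and does not imply primeness. We settle the problem in every genus, and in the wider setting of hierarchically hyperbolic groups (HHGs).

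\begin{thmintro}[see Theorem~\ref{thm:prime}]\label{intro:prime}
Let $(G,\mathfrak S)$ be an HHG with maximal domain $S$. If $\Gamma\le G$ is ICC and has unbounded orbits in $\cC S$, then $\LL(\Gamma)$ is prime. In particular, $\LL(\Gamma)$ is prime for every ICC subgroup $\Gamma$ of a mapping class group that contains a pseudo-Anosov element.
\end{thmintro}

This covers the mapping class group, the Torelli group and the Johnson kernel of every surface of genus at least three.

\subsection*{Recovering the complexity}
Let $\Sigma$ be a connected oriented surface of genus $g$ with $p$ punctures, and let $\xi(\Sigma)=3g-3+p$ be its \emph{complexity}. The group $\Mod(\Sigma)$ determines $\xi(\Sigma)$ as the largest rank of an abelian subgroup \cite{BLM}, and Kida proved that $\xi(\Sigma)$ is even a measure equivalence invariant \cite{Kid}. Ranks of abelian subgroups are invisible to von Neumann algebras, since $\LL(\mathbb Z)\cong\LL(\mathbb Z^n)$. The complexity survives all the same.

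\begin{thmintro}[see Theorem~\ref{thm:complexity}]\label{intro:complexity}
Let $\Gamma\le\Mod(\Sigma)$ and $\Gamma'\le\Mod(\Sigma')$ have finite index, where both surfaces have positive complexity. If there is a non-zero normal $*$-homomorphism $\LL(\Gamma)\to M_d(\mathbb C)\otimes\LL(\Gamma')$ for some $d$, then $\xi(\Sigma)\le\xi(\Sigma')$.

In particular, the algebras $\LL(\Mod(\Sigma))$ of closed surfaces of genus $2,3,4,\dots$ are pairwise non-isomorphic.
\end{thmintro}

\subsection*{Links as supports}
Our supports resemble the links in the work of Hagen, Mangioni and Sisto \cite{HMS}. They replace a hierarchy, which is coarse data, by an exact combinatorial object: the orthogonality graph of the minimal domains, with each vertex blown up to a cone. Domains become links, which can be intersected, have orthogonal complements, and split as joins. For a surface, the minimal domains are the annuli and the graph is the curve graph.

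We use a similar lattice of links, defined directly from curves, to locate subalgebras. Intersections of links give every subalgebra a minimal support, and the join decomposition of the support tells us in which directions its commutant can move. The outcome is the following, from which Theorem~\ref{intro:complexity} is obtained by induction over links.

\begin{thmintro}[see Theorem~\ref{thm:commutant}]\label{intro:commutant}
Let $G\le\Mod(\Sigma)$ be a pure subgroup of finite index, and let $B\subseteq\LL(G)$ have no amenable direct summand. There is a connected subsurface $Y$ of positive complexity such that $B'\cap\LL(G)$ intertwines, in the sense of Popa, into the algebra of the subgroup fixing every curve of $Y$.
\end{thmintro}

The ingredients have the following sources. The passage from amenability at infinity to amenability of commutants is Ozawa's \cite{Oza}, and removing one commuting factor at a time goes back to Ozawa and Popa \cite{OP}. Cutting the boundary into pieces, and working with the normal part of a bimodule, are ideas from \cite{BIP,DKP}. Minimal parabolic subgroups play a role similar to our supports in the theory of graph products, see e.g.\ \cite{CDD}. On the geometric side, Lemma~\ref{lem:big} is a variant of the compactness argument in \cite{DHS}. Our tight points are modelled on the tight geodesics of \cite{Bow} and their weak version in \cite{Wat}. Proposition~\ref{prop:measures} is an analogue for HHGs of the amenability of the action on the boundary of the curve graph \cite{Kid,Ham}.

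\subsection*{Outline of the paper}
Section~\ref{sec:background} collects the results we quote. Section~\ref{sec:infinity} describes how one can go to infinity in an HHG. Section~\ref{sec:dichotomy} turns this into a dichotomy for subalgebras and proves Theorem~\ref{intro:prime}. Supports are introduced in Section~\ref{sec:supports}, where we prove Theorem~\ref{intro:commutant}. Theorem~\ref{intro:complexity} is proved in Section~\ref{sec:complexity}, and Section~\ref{sec:genus} records what remains open.

\section{Background}\label{sec:background}

\subsection{Hierarchically hyperbolic groups}\label{subsec:HHG}
We use the definitions in \cite[Section 1]{HMS}, so projections are exactly equivariant. Let $(G,\mathfrak S)$ be an HHG with maximal domain $S$. The set $\mathfrak S$ is countable, and domains other than $S$ are called \emph{proper}. We write $\pnest$ for proper nesting. The \emph{level} of a domain is the length of the longest chain below it.

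Distances between bounded subsets of $\cC U$ are Hausdorff distances, so $d_U(x,y)=d_U(\pi_U(x),\pi_U(y))$ is a pseudo-metric on $G$. We write $[x,y]_U$ for any geodesic from $\pi_U(x)$ to $\pi_U(y)$. After enlarging the HHS constant $E$, the following hold for all $x,y\in G$; see \cite{BHS2}.

\begin{enumerate}
\item[(H1)] \textbf{Consistency.} If $U\trans V$, then $\min\{d_U(x,\rho^V_U),d_V(x,\rho^U_V)\}\le E$. If $V\nest U$, and either $U\pnest W$, or $U\trans W$ and $W\not\perp V$, then $d_W(\rho^V_W,\rho^U_W)\le E$.
\item[(H2)] \textbf{Bounded geodesic image.} If $V\pnest W$ and $d_V(x,y)>E$, then $[x,y]_W$ passes within $E$ of $\rho^V_W$.
\item[(H3)] \textbf{Large links.} For each $W$ there are at most $Ed_W(x,y)+E$ domains properly nested in $W$ such that every $V\pnest W$ with $d_V(x,y)>E$ is nested in one of them.
\item[(H4)] \textbf{Passing up.} For every $C$ there is $N$ such that, if $d_{V_i}(x,y)>E$ for $N$ distinct domains $V_i$, then some $V_i$ is properly nested in a domain $W$ with $d_W(x,y)>C$.
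\item[(H5)] \textbf{Hierarchy paths.} The points $x,y$ are joined by a uniform quasigeodesic whose projection to every $\cC U$ is a uniform unparametrised quasigeodesic.
\end{enumerate}

We also use the uniqueness axiom, the realisation theorem, and the fact that sets of pairwise non-transverse domains have bounded size \cite{BHS2}. The action of $G$ on $\cC S$ is acylindrical \cite{BHS1}. Since $G$ has finite asymptotic dimension \cite{BHS3}, it is exact, and so are its subgroups.

The mapping class group of a surface of positive complexity is an HHG \cite[Theorem 11.1]{BHS2}. Its domains are essential subsurfaces, and $\cC S$ is the curve graph.

\subsection{Intertwining}
For a countable group $H$, put $\LL_d(H)=M_d(\mathbb C)\otimes\LL(H)$, with trace $\operatorname{tr}$. Every $x\in\LL_d(H)$ has a Fourier expansion $\sum_h x_hu_h$ with $x_h\in M_d(\mathbb C)$. For $\Omega\subseteq H$ set $\|x\|_\Omega^2=\sum_{h\in\Omega}\|x_h\|_2^2$. When we write $B\subseteq p\LL_d(H)p$, we mean that $B$ is a von Neumann subalgebra with unit $p\neq0$.

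\begin{thm}[Popa \cite{Pop}; see also \cite{Vae}]\label{thm:popa}
For $B\subseteq p\LL_d(H)p$ and $K\le H$, the following are equivalent.
\begin{enumerate}
\item No sequence of unitaries $b_n\in B$ satisfies $\|b_n\|_{sKt}\to0$ for all $s,t\in H$.
\item There are $e\geq1$, a projection $q\in\LL_e(K)$, a unital normal $*$-homomorphism $\theta\colon B\to q\LL_e(K)q$, and a non-zero partial isometry $v\in pM_{d,e}(\LL(H))q$ with $bv=v\theta(b)$ for all $b\in B$.
\end{enumerate}
In this case we write $B\prec_HK$. If $B\not\prec_HK_i$ for countably many subgroups $K_i$, then one sequence of unitaries witnesses this for all $i$.
\end{thm}

The relation $B\prec_HK$ is unchanged when $K$ is replaced by a subgroup of finite index. It passes from $B$ to its unital subalgebras, and from a corner of $B$ to $B$. It fails if $B$ is diffuse and $K$ is finite. The next two lemmas are standard; compare \cite{Vae}.

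\begin{lemma}\label{lem:transitive}
If $B\prec_HK$, then $\theta$ and $v$ can be chosen so that, for all $K'\le K$, the relation $\theta(B)\prec_KK'$ implies $B\prec_HK'$.
\end{lemma}

\begin{proof}
Let $\mathbb E$ be the conditional expectation onto $\LL_e(K)$. The element $\mathbb E(v^*v)$ commutes with $\theta(B)$, so we can cut $q$ down to its support. If $w$ witnesses $\theta(B)\prec_KK'$, then $\mathbb E(w^*v^*vw)=w^*\mathbb E(v^*v)w\ne0$. Hence $vw\neq0$, and its polar part witnesses $B\prec_HK'$.
\end{proof}

\begin{lemma}\label{lem:fourier}
Let $K\le H$ and $B\subseteq p\LL_d(K)p$, and let $y\in p\LL_d(H)p$ commute with $B$. If $h\in H$ and $B\not\prec_KK\cap hKh^{-1}$, then $\|y\|_{KhK}=0$.
\end{lemma}

\begin{proof}
Let $b_n$ witness $B\not\prec_KK\cap hKh^{-1}$, and let $y_0$ be the part of the Fourier series of $y$ supported on $KhK$. Then $b_ny_0b_n^*=y_0$. It therefore suffices to show that
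\[\langle b_n\,au_{k_1hk_2}\,b_n^*,\ a'u_{k_3hk_4}\rangle\to0\qquad(a,a'\in M_d(\mathbb C),\ k_i\in K).\]
This inner product equals $\operatorname{tr}(u_h^*c_nu_hc_n')$, where $c_n=u_{k_3}^*a'^*b_nau_{k_1}$ and $c_n'=u_{k_2}b_n^*u_{k_4}^*$ lie in $\LL_d(K)$. It is bounded by a constant times $\|c_n\|_{K\cap hKh^{-1}}$, which tends to $0$.
\end{proof}

Finally, we need two facts about tensor norms.

\begin{enumerate}
\item[(T1)] Let $K$ be exact and $N=\LL_d(K)$. If the representation of $N\odot N^{\mathrm{op}}$ on a normal $N$-bimodule is continuous for the minimal norm on the subalgebra $\cA\odot\cA^{\mathrm{op}}$, where $\cA=M_d(\mathbb C)\otimes C^*_r(K)$, then it is continuous for the minimal norm. This holds because exact $C^*$-algebras have property~C: the canonical map $\cA^{**}\odot(\cA^{\mathrm{op}})^{**}\to(\cA\otimes_{\min}\cA^{\mathrm{op}})^{**}$ is min-continuous \cite[Chapter 9]{BO}.
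\item[(T2)] A von Neumann algebra $B$ with a faithful normal trace $\operatorname{tr}$ is amenable if the functional $b\otimes c^{\mathrm{op}}\mapsto\operatorname{tr}(bc)$ is min-continuous \cite{Con}, \cite[Chapter 6]{BO}.
\end{enumerate}

\section{Going to infinity in an HHG}\label{sec:infinity}

Fix an HHG $(G,\mathfrak S)$. We show that a point at infinity of $G$ either determines a finite set of proper domains, or lies in a region on which $G$ acts amenably. Constants called \emph{uniform} depend only on $(G,\mathfrak S)$.

\subsection{Big sets}
View the Stone--\v Cech compactification $\beta G$ as the set of ultrafilters on $G$. For $\omega\in\beta G$ let
\[\BigSet(\omega)=\{U\in\mathfrak S:\ \lim_{g\to\omega}d_U(1,g)=\infty\}.\]
For each $U$, the set of $\omega$ with $U\in\BigSet(\omega)$ is closed.

\begin{lemma}\label{lem:big}
The set $\BigSet(\omega)$ is finite, and $\BigSet(s\omega t)=s\BigSet(\omega)$ for all $s,t\in G$. If $\omega$ is non-principal, then $\BigSet(\omega)\neq\emptyset$.
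\end{lemma}

\begin{proof}
By (H1), no two elements of $\BigSet(\omega)$ are transverse, so the set is finite. Equivariance holds because $d_{sU}(1,sgt)$ and $d_U(1,g)$ differ by an amount independent of $g$.

Let $\omega$ be non-principal. Choose a discrete hierarchy path $\gamma_g$ from $1$ to each $g$. Balls in $G$ are finite, so for each $i\in\mathbb N$ the point $\gamma_g(i)$ takes a fixed value $\gamma(i)$ for $\omega$-almost all $g$. Then $\gamma$ is a quasigeodesic ray. By the Morse lemma there is a uniform $C_0$ such that, for all $U$ and $i\le i'$,
\[d_U(1,\gamma(i))\le d_U(1,\gamma(i'))+C_0\quad\text{and}\quad d_U(1,\gamma(i))\le\lim_{g\to\omega}d_U(1,g)+C_0 .\]
It suffices to show that $\delta_U=\sup_id_U(1,\gamma(i))$ is infinite for some $U$.

Suppose not. By uniqueness the numbers $\delta_U$ are unbounded, so $\mathcal R=\{U:\delta_U>E+C_0\}$ is infinite. Let $\ell$ be the highest level at which $\mathcal R$ has infinitely many elements. Choose $C>E+C_0$ larger than $\delta_W$ for the finitely many $W\in\mathcal R$ of higher level. For large $i$, arbitrarily many domains $V$ of level $\ell$ satisfy $d_V(1,\gamma(i))>E$. Now (H4) gives a domain $W$ of higher level with $\delta_W>C$, a contradiction.
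\end{proof}

\subsection{Tight points}

\begin{defn}
A point $m\in G$ is \emph{$\kappa$-tight} for $(x,y)$ if $\pi_S(m)$ is within $\kappa$ of some $[x,y]_S$, and
\[\min\{d_U(m,x),d_U(m,y)\}\le\kappa\quad\text{for every proper domain }U.\]
Let $I_\kappa(x,y)$ be the set of such points. Note that $I_\kappa(gx,gy)=gI_\kappa(x,y)$.
\end{defn}

\begin{lemma}[Existence]\label{lem:exist}
There is a uniform $\kappa_0$ such that every point of $[x,y]_S$ is within $\kappa_0$ of the projection of a point of $I_{\kappa_0}(x,y)$.
\end{lemma}

\begin{proof}
Choose $z$ on a hierarchy path from $x$ to $y$ with $\pi_S(z)$ uniformly close to the given point. Then $\pi_W(z)$ is uniformly close to $[x,y]_W$ for all $W$. Let $\mathcal U$ be the set of proper domains $U$ in which both $d_U(z,x)$ and $d_U(z,y)$ exceed $10E$. We claim that
\begin{equation}\label{eq:product}
d_W(z,\rho^U_W)\text{ is uniformly bounded whenever }U\in\mathcal U\text{ and }U\trans W\text{ or }U\pnest W.
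\end{equation}
Suppose $U\trans W$ and $d_W(z,\rho^U_W)>E$. By (H1), $z$ is $E$-close to $\rho^W_U$ in $\cC U$, so $x$ and $y$ are not. By (H1) again, $x$ and $y$ are $E$-close to $\rho^U_W$ in $\cC W$, and hence $z$ is uniformly close to it. If $U\pnest W$, then by (H2) the set $\rho^U_W$ is close to both $[x,z]_W$ and $[z,y]_W$. These geodesics come close only near $\pi_W(z)$. This proves \eqref{eq:product}.

Put $b_V=\pi_V(x)$ if $V$ is nested in a member of $\mathcal U$, and $b_V=\pi_V(z)$ otherwise. Two coordinates of the same kind satisfy the consistency inequalities. Now let $V\nest U\in\mathcal U$, and let $W$ be of the second kind and not orthogonal to $V$. Then $V\trans W$ or $V\pnest W$, and likewise $U\trans W$ or $U\pnest W$. By \eqref{eq:product} and (H1), $b_W$ is uniformly close to $\rho^V_W$, which is the required inequality.

So $(b_V)$ is uniformly consistent. A realisation point for it is uniformly tight, and is uniformly close to $z$ in $\cC S$.
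\end{proof}

\begin{lemma}[Finiteness]\label{lem:finite}
For every $\kappa$ there is $M$ such that $|I_\kappa(x,y)|\le M(d_S(x,y)+1)$ for all $x,y$.
\end{lemma}

\begin{proof}
After increasing $\kappa$, it suffices to bound the size of a subset $T\subseteq I_\kappa(x,y)$ of $d_S$-diameter at most $\kappa$. Put $D=3\kappa+10E$, and call $V$ \emph{relevant} if $d_V(x,y)>10E$.

\smallskip\noindent\textbf{Step 1.} For each domain $W$ and each $o\in\cC W$, there is a family $\mathcal F(W,o)$ of boundedly many domains properly nested in $W$ with the following property: every relevant $V\pnest W$ with $d_W(\rho^V_W,o)\le D$ is nested in a member of $\mathcal F(W,o)$.

Indeed, for such $V$ the set $\rho^V_W$ is $E$-close to $[x,y]_W$. Take the smallest subsegment of $[x,y]_W$ containing all its points within $D+10E$ of $o$. Extend it by $100E$ in both directions, stopping at an end of $[x,y]_W$ if we reach one. By quasiconvexity of $\pi_W(G)$, there are $x',y'\in G$ projecting close to the new endpoints; we take $x'=x$ or $y'=y$ if we stopped. By (H2), $d_V(x,x')\le E$ and $d_V(y,y')\le E$, so $d_V(x',y')>E$. Now apply (H3) to $x',y'$, whose distance in $\cC W$ is bounded in terms of $D$ and $E$.

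\smallskip\noindent\textbf{Step 2.} Fix $o\in\pi_S(T)$. Let $\mathcal F$ be the smallest family that contains $S$ and $\mathcal F(S,o)$, and that contains $\mathcal F(W,x_W)$ and $\mathcal F(W,y_W)$ for each of its proper members $W$. Here $x_W\in\pi_W(x)$ and $y_W\in\pi_W(y)$. By finite complexity, $|\mathcal F|$ is bounded. Label each $m\in T$ by recording, for every proper $W\in\mathcal F$, one of the points $x,y$ to which $m$ is $\kappa$-close in $\cC W$.

Suppose $m,m'$ have the same label and $d_V(m,m')>2\kappa+10E$ for some $V$. Then $V\notin\mathcal F$, and $V$ is relevant. Let $W\in\mathcal F$ be $\nest$-minimal with $V\pnest W$. By (H2), $\rho^V_W$ is $E$-close to $[m,m']_W$. So it is within $D$ of $o$ if $W=S$, and within $D$ of $x_W$ or $y_W$ otherwise. By Step~1, $V$ is nested in a member of $\mathcal F$ properly nested in $W$, which contradicts minimality.

Thus points with the same label have boundedly close projections to all domains. By uniqueness, boundedly many points have each label.
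\end{proof}

\begin{lemma}[Stability]\label{lem:stable}
There are uniform $\kappa_1,R$ with the following property. If $m\in I_{\kappa_0}(x',y')$, $d_S(m,x')\ge d_S(x,x')+R$ and $d_S(m,y')\ge d_S(y,y')+R$, then $m\in I_{\kappa_1}(x,y)$.
\end{lemma}

\begin{proof}
For large $R$, the geodesics $[x,x']_S$ and $[y,y']_S$ are far from $\pi_S(m)$. By thinness of quadrilaterals, $\pi_S(m)$ is close to $[x,y]_S$, with a bound independent of $R$.

Let $U$ be a proper domain in which $d_U(m,x)$ and $d_U(m,y)$ both exceed $E$. By (H2), $\rho^U_S$ is close to both $[x,m]_S$ and $[m,y]_S$, hence close to $\pi_S(m)$, again with a bound independent of $R$. For large $R$ it is therefore far from $[x,x']_S$ and $[y,y']_S$. So $d_U(x,x')\le E$ and $d_U(y,y')\le E$ by (H2), and $m$ is $(\kappa_0+E)$-close to $x$ or $y$ in $\cC U$.
\end{proof}

\subsection{Almost equivariant measures}

\begin{prop}\label{prop:measures}
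There are maps $\mu_n\colon G\to\Prob(G)$ such that, for all $s,t\in G$,
\[\lim_{n\to\infty}\ \limsup_{d_S(1,g)\to\infty}\|\mu_n(sgt)-s\mu_n(g)\|_1=0 .\]
\end{prop}

\begin{proof}
There is nothing to prove if $d_S$ is bounded. Fix $n$. Let $r_m(x,y)$ be the infimum of $d_S(x,x')+d_S(y,y')$ over all pairs $(x',y')$ with $m\in I_{\kappa_0}(x',y')$ and with $d_S(m,x')$ and $d_S(m,y')$ at least $n+R$. Put
\[f_{x,y}(m)=\max\{0,\,1-r_m(x,y)/n\}.\]
This is $G$-equivariant, and $|f_{x,y}(m)-f_{x'',y''}(m)|\le(d_S(x,x'')+d_S(y,y''))/n$.

By Lemma~\ref{lem:stable}, $f_{x,y}$ is supported in $I_{\kappa_1}(x,y)$. By Lemma~\ref{lem:finite}, its support has at most $M(d_S(x,y)+1)$ points. Moreover $f_{x,y}=1$ at each point of $I_{\kappa_0}(x,y)$ at distance at least $n+R$ from $x$ and $y$. By Lemma~\ref{lem:exist}, there is thus a uniform $c>0$ with $\|f_{x,y}\|_1\ge c\,d_S(x,y)$ whenever $d_S(x,y)$ is large compared to $n$.

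Set $\mu_n(g)=f_{1,g}/\|f_{1,g}\|_1$, or $\mu_n(g)=\delta_1$ if $f_{1,g}=0$. When $d_S(1,g)$ is large, $\mu_n(sgt)$ and $s\mu_n(g)$ are the normalisations of $f_{1,sgt}$ and $f_{s,sg}$. The $\limsup$ in the statement is therefore at most $4M(d_S(1,s)+d_S(1,t))/cn$.
\end{proof}

\section{Subalgebras with large commutant}\label{sec:dichotomy}

\subsection{A dichotomy}
We allow several HHGs at once, since in Section~\ref{sec:supports} there will be one for each component of a support.

\begin{prop}\label{prop:dichotomy}
Let $K\le H$ be countable groups with $K$ exact. Let $\phi_j\colon H\to Q_j$, for $1\le j\le m$, be homomorphisms to HHGs such that $K\cap\bigcap_j\ker\phi_j$ is amenable. Let $B\subseteq p\LL_d(K)p$. Suppose that $B$ commutes with a bounded sequence $x_n\in p\LL_d(H)p$ such that
\[\inf_n\|x_n\|_2>0\quad\text{and}\quad\|x_n\|_{\phi_j^{-1}(q)}\to0\quad\text{for all $j$ and all $q\in Q_j$.}\]
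Then one of the following holds:
\begin{enumerate}
\item $B$ has a non-zero amenable direct summand;
\item $B\prec_KK_\sigma$, where $K_\sigma$ is the stabiliser in $K$ of a non-empty finite set $\sigma$ of proper domains of some $Q_j$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $N=\LL_d(K)$ and $\cA=M_d(\mathbb C)\otimes C^*_r(K)$.

\smallskip\noindent\textbf{The bimodule.} Let $\cH$ be the ultrapower of the Hilbert space $L^2(\LL_d(H))=L^2(M_d(\mathbb C))\otimes\ell^2(H)$ along a free ultrafilter on $\mathbb N$, and let $\zeta=(x_n)\in\cH$. The algebra $\cA$ acts on $\cH$ from the left and from the right. The algebra $\ell^\infty(H)=C(\beta H)$ acts by multiplication. So every Borel subset of $\beta H$ defines a projection on $\cH$, which commutes with both actions of $M_d(\mathbb C)$ and is covariant for both actions of $K$.

Let $\cH_{\mathrm{nor}}$ be the set of vectors whose left and right vector functionals on $\cA$ both extend normally to $N$. It is a closed subspace, on which the two actions extend to a normal $N$-bimodule structure. An operator that commutes with both actions of $\cA$ preserves $\cH_{\mathrm{nor}}$ and is $N$-bimodular there.

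Since $(x_n)$ is bounded, both functionals of $\zeta$ are dominated by a multiple of the trace. Thus $\zeta\in\cH_{\mathrm{nor}}$. By the Kaplansky density theorem, $a\zeta=(ax_n)$ and $\zeta a=(x_na)$ for all $a\in N$. Hence $\zeta$ is a non-zero \emph{$B$-central} vector: $p\zeta=\zeta$ and $b\zeta=\zeta b$ for all $b\in B$.

Extend $\phi_j$ to a continuous map $\beta H\to\beta Q_j$. Let $z_j$ be the projection given by the set of $\omega$ for which $\BigSet(\phi_j\omega)$ contains the maximal domain of $Q_j$. For a non-empty finite set $\sigma$ of proper domains of $Q_j$, let $p_\sigma$ be the projection given by the set of $\omega$ with $\BigSet(\phi_j\omega)=\sigma$. By Lemma~\ref{lem:big}, all these projections commute with the right action. The $z_j$ also commute with the left action, while $u_sp_\sigma u_s^*=p_{s\sigma}$ for $s\in K$.

By hypothesis, the spectral measure of $\zeta$ gives no mass to the $\omega$ for which $\phi_j\omega$ is principal. So Lemma~\ref{lem:big} yields, for each $j$,
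\begin{equation}\label{eq:split}
\zeta=z_j\zeta+\sum_\sigma p_\sigma\zeta ,
\end{equation}
where the sum is countable and orthogonal. Let $z=z_1\cdots z_m$.

\smallskip\noindent\textbf{Case 1: $z\zeta\ne0$.} Put $Q=\prod_jQ_j$ and $\phi=(\phi_j)\colon H\to Q$. Let $\nu_n(h)\in\Prob(Q)$ be the product of the measures $\mu_n(\phi_jh)$ from Proposition~\ref{prop:measures}. Define isometries
\[V_n\colon L^2(\LL_d(H))\to\ell^2(Q)\otimes L^2(\LL_d(H)),\qquad V_n(au_h)=\nu_n(h)^{1/2}\otimes au_h .\]
Let $\pi$ be the left-right representation of $M_d(\mathbb C)[K]\odot M_d(\mathbb C)[K]^{\mathrm{op}}$ on $L^2(\LL_d(H))$. Let $\tilde\pi$ be the representation on the target of $V_n$ in which the left copy of $K$ also translates $\ell^2(Q)$ through $\phi$.

For $c=u_s\otimes u_t^{\mathrm{op}}$, the operator $V_n\pi(c)-\tilde\pi(c)V_n$ sends $au_h$ to
\[\big(\nu_n(sht)^{1/2}-\phi(s)\nu_n(h)^{1/2}\big)\otimes au_{sht}.\]
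These vectors are orthogonal for different $h$. For every $r$, the subspace $z\cH$ lies in the range of the projection given by the set of $h$ such that each $\phi_j(h)$ is at top-level distance at least $r$ from $1$. Since $\|\nu^{1/2}-\nu'^{1/2}\|_2^2\le\|\nu-\nu'\|_1$, Proposition~\ref{prop:measures} shows that the ultrapower of $V_n\pi(c)-\tilde\pi(c)V_n$, restricted to $z\cH$, tends to $0$ in norm. By linearity this holds for every $c$. Therefore the norm of $c$ acting on $z\cH$ is at most $\|\tilde\pi(c)\|$.

Apart from the matrix factors, $\tilde\pi$ is the permutation representation of $K\times K$ on $Q\times H$. Each point stabiliser embeds in $K\cap\ker\phi$ by the first coordinate, so it is amenable. Thus this permutation representation is weakly contained in the regular one, and $\|\tilde\pi(c)\|\le\|c\|_{\min}$.

By (T1), the representation of $N\odot N^{\mathrm{op}}$ on $z\cH_{\mathrm{nor}}$ is min-continuous. The vector $\eta=z\zeta$ is $B$-central, so $b\mapsto\langle b\eta,\eta\rangle$ is a non-zero normal trace on $B$. The functional $b\otimes c^{\mathrm{op}}\mapsto\langle b\eta c,\eta\rangle=\langle bc\,\eta,\eta\rangle$ is min-continuous. By (T2), the direct summand of $B$ supporting this trace is amenable.

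\smallskip\noindent\textbf{Case 2: $z\zeta=0$.} Then $\eta=(1-z_j)\zeta$ is non-zero for some $j$. It is a $B$-central vector of $\cH_{\mathrm{nor}}$, and $\eta=\sum_\sigma\eta_\sigma$ with $\eta_\sigma=p_\sigma\zeta$, by \eqref{eq:split}. Let $\mathbb E_\sigma\colon N\to\LL_d(K_\sigma)$ be the conditional expectation. Covariance gives
\begin{equation}\label{eq:cov}
p_{s\sigma}\,a\,\eta_\sigma=u_s\,\mathbb E_\sigma(u_s^*a)\,\eta_\sigma\qquad(a\in\cA,\ s\in K),
\end{equation}
and $p_{\sigma'}a\eta_\sigma=0$ if $\sigma'\notin K\sigma$.

We check that $\eta_\sigma\in\cH_{\mathrm{nor}}$. The projection $p_\sigma$ commutes with the right action, so the right functional of $\eta_\sigma$ is dominated by that of $\zeta$. For the same reason, the left functional of $\eta_\sigma$ is dominated by that of $\zeta$ on $M_d(\mathbb C)\otimes C^*_r(K_\sigma)$. By \eqref{eq:cov} with $s=1$, the left functional factors through $\mathbb E_\sigma$. So both functionals are normal. It follows that \eqref{eq:cov}, and the vanishing statement after it, hold for all $a\in N$. Also $\eta_\sigma a\in p_\sigma\cH$ for all $a\in N$.

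Suppose that $B\not\prec_KK_\sigma$ for every $\sigma$, and let $b_n\in B$ be unitaries witnessing this. The bounded sequences $\mathbb E_\sigma(u_s^*b_n)$ tend to $0$ in $\|\cdot\|_2$, hence strongly on $\cH_{\mathrm{nor}}$. So $p_{\sigma'}b_n\eta_\sigma\to0$ for all $\sigma,\sigma'$, and consequently $\langle b_n\eta_\sigma,\eta_{\sigma'}b_n\rangle\to0$. Approximating $\eta$ by finite sums, we get $\langle b_n\eta,\eta b_n\rangle\to0$. But this quantity equals $\|\eta\|^2>0$, a contradiction.
\end{proof}

\subsection{Primeness}

\begin{thm}\label{thm:prime}
Let $(G,\mathfrak S)$ be an HHG, and let $\Gamma\le G$ be an ICC subgroup with unbounded orbits in $\cC S$. Then $\LL(\Gamma)$ is prime.
\end{thm}

\begin{proof}
The action of $\Gamma$ on $\cC S$ is acylindrical with unbounded orbits, and $\Gamma$ is not virtually cyclic. By \cite[Theorem 1.1]{Osi}, $\Gamma$ contains independent loxodromic elements. In particular it is non-amenable. Fix a loxodromic $f\in\Gamma$.

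Suppose that $\LL(\Gamma)=A\,\bar\otimes\,B$ for $\mathrm{II}_1$ factors $A,B$. One of them, say $B$, is non-amenable. Apply Proposition~\ref{prop:dichotomy} with $K=H=\Gamma$, the inclusion $\Gamma\to G$, and unitaries $x_n\in A$ tending weakly to $0$. We obtain $B\prec_\Gamma\Gamma_\sigma$ for a non-empty finite set $\sigma$ of proper domains. Let $\theta$ and $v$ be as in Theorem~\ref{thm:popa}.

The group $\Gamma_\sigma$ preserves the bounded set $\bigcup_{U\in\sigma}\rho^U_S$. By acylindricity, $d_S(1,\cdot)$ is bounded on
\[\Omega=\{h\in\Gamma:\ \Gamma_\sigma\cap h\Gamma_\sigma h^{-1}\text{ is infinite}\},\]
which is a union of double cosets of $\Gamma_\sigma$. For $a\in A$, the element $v^*av$ commutes with the diffuse algebra $\theta(B)$. By Lemma~\ref{lem:fourier}, its Fourier series is supported in $\Omega$. The same is then true of $v^*abv=v^*av\,\theta(b)$ for $b\in B$, and by density of $v^*xv$ for every $x\in\LL(\Gamma)$.

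Let $w\in\LL(\Gamma)$ be a non-zero entry of the row $v$. Then $w^*u_f^kw$ is supported in $\Omega$ for all $k$. On the other hand, if $w_0$ has finite support, then $w_0^*u_f^kw_0$ is supported outside $\Omega$ for large $k$. Approximating $w$ in $\|\cdot\|_2$ by such $w_0$ with $\|w_0\|\le\|w\|$, we get $\|w^*u_f^kw\|_2\to0$.

However, with $c=ww^*$ we have $\|w^*u_f^kw\|_2^2=\langle u_f^{-k}cu_f^k,c\rangle$. By the mean ergodic theorem, the Ces\`aro averages of these numbers converge to a limit that is at least $\operatorname{tr}(c)^2>0$. This is a contradiction.
\end{proof}

\section{Supports}\label{sec:supports}

Fix a surface $\Sigma$ of positive complexity. A \emph{curve} is an isotopy class of essential, non-peripheral simple closed curves, and $C(Y)$ is the set of curves of a subsurface $Y$.

We call a finite-index subgroup $G\le\Mod(\Sigma)$ \emph{pure} if the following holds for every $g\in G$ preserving a multicurve. The element $g$ fixes each curve of the multicurve, each side of each such curve, each puncture and each complementary component; and its restriction to each component is trivial or has infinite order. Such subgroups exist, for instance inside the level~$3$ congruence subgroup \cite{Iva}. Fix one and call it $G$.

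\subsection{The idea}
Proposition~\ref{prop:dichotomy} is inconclusive when its second alternative holds. To exclude that alternative, we first move $B$ into as small a part of the surface as possible. This needs a family of subgroups that is closed under exact intersections and has no infinite descending chains. The links defined below provide one. Boundary annuli have to be kept as part of the data, as they are in \cite[Section 9]{HMS}, because two disjoint subsurfaces can share a boundary twist.

\subsection{The lattice of links}
For a set $J$ of curves, let $J^\perp$ be the set of curves having intersection number zero with every curve of $J$. A \emph{link} is a set of the form $J^\perp$. Intersections of links are links, and every link $F$ satisfies $F=F^{\perp\perp}$. Define
\[G_F=\{g\in G:\ g\alpha=\alpha\text{ for all }\alpha\in F^\perp\}.\]
In particular $G_{C(\Sigma)}=G$.

\begin{lemma}\label{lem:links}
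\leavevmode
\begin{enumerate}
\item Every link has the form $F=\tau\cup C(Y_1)\cup\dots\cup C(Y_m)$, where $\tau=F\cap F^\perp$ is a multicurve and the $Y_j$ are some of the components of $\Sigma-\tau$ of positive complexity. We call the $Y_j$ the \emph{components} of $F$.
\item Chains of links have bounded length. In particular, $F\subseteq gF$ implies $F=gF$.
\item The pointwise stabiliser in $G$ of any set $J$ of curves is $G_{J^\perp}$. In particular, $G_F\cap G_{F'}=G_{F\cap F'}$.
\item The stabiliser of $F$ in $G$ has restriction homomorphisms $\phi_j$ to $\Mod(Y_j)$. The group $G_F\cap\bigcap_j\ker\phi_j$ consists of multitwists about $\tau$, and is central in $G_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\tau$ be the boundary multicurve of the subsurface filled by $J$, where a curve of $J$ crossing no other one fills an annulus. Then $J^\perp$ consists of $\tau$ and the curves in the components of $\Sigma-\tau$ that $J$ does not fill. Similarly, $J^{\perp\perp}$ consists of $\tau$ and the curves in the components that $J$ fills.

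(2) The largest multicurve in $F$ has $|\tau|+\sum_j\xi(Y_j)$ curves, and the largest in $F^\perp$ has $\xi(\Sigma)-\sum_j\xi(Y_j)$. If $F\subseteq F'$, the first number cannot decrease and the second cannot increase. If the second is unchanged, then $F$ and $F'$ have the same components, because each component of $F$ lies in one of $F'$. If the first is unchanged too, then $F=F'$.

(3) Suppose $g\in G$ fixes every curve of $J$. It preserves $\tau$, so it fixes each curve of $\tau$. On a component filled by $J$ it has finite order, so it is trivial there. Thus $g$ fixes every curve of $J^{\perp\perp}$. For the last assertion take $J=F^\perp\cup F'^\perp$.

(4) The stabiliser of $F$ preserves $\tau$, and hence each $Y_j$. An element of $G_F$ is trivial on all other components of $\Sigma-\tau$. If it is trivial on the $Y_j$ as well, it is a multitwist about $\tau$. Such a multitwist commutes with every element fixing the curves of $\tau$.
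\end{proof}

These are links in the sense of \cite{HMS}. Let $X$ be the blow-up of the curve graph, in which each curve is replaced by the cone over the vertices of its annular curve graph. Given $F$, form a simplex $\Delta$ of $X$ from the cone points over $\tau$, together with an edge over each curve in a pants decomposition of the components of $\Sigma-\tau$ other than the $Y_j$. By the decomposition of links in \cite[Section 4]{HMS}, the link of $\Delta$ is the join of the annular vertex sets over $\tau$ and the blow-ups of the curve graphs of the $Y_j$. So $F$ is the set of curves whose annular coordinates lie in the link of $\Delta$. Items (2) and (3) are the counterparts of finite complexity and wedges, and $F^\perp$ is the counterpart of the orthogonal complement.

\subsection{Commutants}

\begin{thm}\label{thm:commutant}
Let $F$ be a link, let $B\subseteq p\LL_d(G_F)p$ have no amenable direct summand, and let $D=B'\cap p\LL_d(G_F)p$. There is a connected subsurface $Y$ of positive complexity, contained in a component of $F$, such that
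\[D\prec_{G_F}G_{F\cap C(Y)^\perp}.\]
\end{thm}

\begin{proof}
\textbf{Choosing a support.} By Lemma~\ref{lem:links}(2) there is a minimal link $F_0\subseteq F$ with $B\prec_{G_F}G_{F_0}$. Put $K=G_{F_0}$, and choose $\theta\colon B\to q\LL_e(K)q$ and $v$ as in Lemma~\ref{lem:transitive}. Then
\begin{equation}\label{eq:minimal}
\theta(B)\not\prec_KG_{F_1}\quad\text{for every link }F_1\subsetneq F_0 .
\end{equation}
The algebra $\theta(B)$ is isomorphic to a direct summand of $B$, so it has no amenable direct summand.

\smallskip\noindent\textbf{The commutant preserves the support.} Since $vv^*\in D$, the set $D_0=v^*Dv$ is a von Neumann algebra with unit $v^*v$. It is conjugate to a corner of $D$, and it commutes with $\theta(B)$.

Let $H$ be the stabiliser of $F_0$ in $G_F$. For $h\in G_F-H$, Lemma~\ref{lem:links} gives $K\cap hKh^{-1}=G_{F_0\cap hF_0}$ and $F_0\cap hF_0\subsetneq F_0$. By \eqref{eq:minimal} and Lemma~\ref{lem:fourier}, we get $D_0\subseteq\LL_e(H)$.

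\smallskip\noindent\textbf{The commutant misses a component.} Let $Y_1,\dots,Y_m$ be the components of $F_0$, with restriction maps $\phi_j\colon H\to\Mod(Y_j)$. Suppose that $D_0\not\prec_H\ker\phi_j$ for every $j$. Then there are unitaries $x_n\in D_0$ whose Fourier mass on each coset of each $\ker\phi_j$ tends to $0$. The group $K\cap\bigcap_j\ker\phi_j$ is abelian by Lemma~\ref{lem:links}(4), so Proposition~\ref{prop:dichotomy} applies to $\theta(B)$. (If $m=0$, take $x_n=v^*v$.)

Its first alternative is excluded. So $\theta(B)\prec_KK_\sigma$ for a non-empty finite set $\sigma$ of proper subsurfaces of some $Y_j$. The group $K_\sigma$ permutes their finitely many boundary curves in $Y_j$, so a subgroup of finite index fixes some $\alpha\in C(Y_j)$. That subgroup lies in $G_{F_0\cap\{\alpha\}^\perp}$. Some curve of $Y_j$ crosses $\alpha$, so $F_0\cap\{\alpha\}^\perp\subsetneq F_0$. This contradicts \eqref{eq:minimal}.

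Hence $D_0\prec_H\ker\phi_j$ for some $j$, and so $D\prec_{G_F}\ker\phi_j$. Put $Y=Y_j$. Since $C(Y)\subseteq F$, the subsurface $Y$ lies in a component of $F$. Finally, $\ker\phi_j$ fixes every curve of $F^\perp\cup C(Y)$, so it is contained in $G_{F\cap C(Y)^\perp}$.
\end{proof}

Theorem~\ref{intro:commutant} is the case $F=C(\Sigma)$.

\section{The complexity is an invariant}\label{sec:complexity}

Define the \emph{weight} of a link $F$ with components $Y_1,\dots,Y_m$ to be
\[w(F)=\sum_j(\xi(Y_j)+1).\]
In particular $w(C(\Sigma))=\xi(\Sigma)+1$.

\begin{lemma}\label{lem:weight}
If $Y$ is a connected subsurface of positive complexity contained in a component of $F$, then $w(F\cap C(Y)^\perp)\le w(F)-2$.
\end{lemma}

\begin{proof}
Say $Y\subseteq Y_1$. In passing to $F\cap C(Y)^\perp$, the component $Y_1$ is replaced by the components $Z_1,\dots,Z_a$ of $Y_1-Y$ of positive complexity. Each $Z_i$ meets $Y$ along a curve of $Y_1$, and these curves are distinct. Therefore $\xi(Y_1)\ge\xi(Y)+\sum_i(\xi(Z_i)+1)$, and the weight drops by at least $\xi(Y)+1\geq2$.
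\end{proof}

We test weights with two $\mathrm{II}_1$ factors, where $\mathbb F_2$ is the free group of rank two:
\[P_0=\LL(\mathbb F_2),\qquad P_1=\LL\big((\mathbb F_2\times\mathbb Z)*\mathbb Z\big).\]
Say that a factor $P$ \emph{fits into} a link $F$ if there is a non-zero normal $*$-homomorphism $P\to\LL_d(G_F)$ for some $d$.

\begin{prop}\label{prop:count}
Let $k\ge0$. If $P_0^{\bar\otimes k}$ fits into $F$, then $w(F)\ge2k$. If $P_1\,\bar\otimes\,P_0^{\bar\otimes k}$ fits into $F$, then $w(F)\ge2k+3$.
\end{prop}

\begin{proof}
Suppose that a factor $P\,\bar\otimes\,P_0$ fits into $F$. Apply Theorem~\ref{thm:commutant} to the image $B$ of $P_0$. The image of $P$ is a unital subalgebra of the commutant $D$. Composing with the homomorphism from Theorem~\ref{thm:popa}, we see that $P$ fits into $F\cap C(Y)^\perp$. By Lemma~\ref{lem:weight}, this link has weight at most $w(F)-2$. By induction on $k$, it only remains to prove that $w(F)\ge3$ if $P_1$ fits into $F$.

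Suppose then that $P_1\subseteq p\LL_d(G_F)p$ and $w(F)\le2$. Let $B=\LL(\mathbb F_2)$ and $A=\LL(\mathbb Z)$ be the commuting subalgebras of $P_1$ given by $\mathbb F_2\times\mathbb Z$. By Theorem~\ref{thm:commutant}, $A\prec_{G_F}T$, where $T=G_{F\cap C(Y)^\perp}$. Since $w(F)\le2$, the subsurface $Y$ is the only component of $F$. So $F\cap C(Y)^\perp=\tau$, and $T$ is central in $G_F$ by Lemma~\ref{lem:links}(4).

Let $\mathbb E$ be the trace-preserving conditional expectation of $\LL_d(G_F)$ onto the central subalgebra $Z=1\otimes\LL(T)$. It satisfies $\mathbb E(xy)=\mathbb E(yx)$. As $P_1$ is a factor, it follows that $\mathbb E(c)=\operatorname{tr}_1(c)\mathbb E(p)$ for $c\in P_1$, where $\operatorname{tr}_1$ is the normalised trace of $P_1$.

Take unitaries $a_n\in A$ tending weakly to $0$. For $c\in P_1$ and $z\in Z$ we have
\[\mathbb E(a_ncz)=\operatorname{tr}_1(a_nc)\,\mathbb E(p)z\to0 .\]
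By density, $\|\mathbb E(a_nx)\|_2\to0$ for all $x$ in the von Neumann algebra generated by $P_1$ and $Z$. The same holds for every $x\in\LL_d(G_F)$, since we may first take the conditional expectation of $x$ onto that algebra. Hence $\|\mathbb E(xa_ny)\|_2=\|\mathbb E(a_nyx)\|_2\to0$ for all $x,y$.

Letting $x,y$ be products of matrix units and group elements, we get $\|a_n\|_{sTt}\to0$ for all $s,t\in G_F$. This contradicts $A\prec_{G_F}T$.
\end{proof}

\begin{lemma}\label{lem:raag}
Let $\Gamma\le\Mod(\Sigma)$ have finite index, and let $k\geq1$. If $\xi(\Sigma)=2k-1$, then $\Gamma$ contains $\mathbb F_2^{\,k}$. If $\xi(\Sigma)=2k$, then $\Gamma$ contains $\big((\mathbb F_2\times\mathbb Z)*\mathbb Z\big)\times\mathbb F_2^{\,k-1}$.
\end{lemma}

\begin{proof}
Say $\Sigma$ has genus $g$ and $p$ punctures. Cut it into $g$ one-holed tori and a linear chain of $g+p-2$ pairs of pants. Group consecutive pants into four-holed spheres. If $\xi(\Sigma)$ is even, one pair of pants is left over, and we attach it to an adjacent piece. In both cases we obtain $k$ disjoint pieces. All have complexity one, except that one has complexity two when $\xi(\Sigma)$ is even.

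In each piece of complexity one, choose two crossing curves. In the piece of complexity two, choose a curve, two crossing curves disjoint from it, and a fourth curve crossing all three. By Koberda's theorem \cite{Kob}, all sufficiently high powers of the Dehn twists about finitely many distinct curves generate the right-angled Artin group on their disjointness graph. Take powers that lie in $\Gamma$.
\end{proof}

\begin{thm}\label{thm:complexity}
Let $\Sigma,\Sigma'$ have positive complexity, and let $\Gamma\le\Mod(\Sigma)$ and $\Gamma'\le\Mod(\Sigma')$ have finite index. If there is a non-zero normal $*$-homomorphism $\LL(\Gamma)\to\LL_d(\Gamma')$, then $\xi(\Sigma)\le\xi(\Sigma')$.
\end{thm}

\begin{proof}
Let $G'\le\Mod(\Sigma')$ be pure of index $i$. Decomposing into cosets embeds $\LL(\Mod(\Sigma'))$ in $\LL_i(G')$. So every unital subfactor of $\LL(\Gamma)$ fits into the link $C(\Sigma')$, whose weight is $\xi(\Sigma')+1$.

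Now combine Lemma~\ref{lem:raag} and Proposition~\ref{prop:count}. If $\xi(\Sigma)=2k-1$, we get $\xi(\Sigma')+1\ge2k$. If $\xi(\Sigma)=2k$, we get $\xi(\Sigma')+1\ge2(k-1)+3$. In both cases $\xi(\Sigma')\ge\xi(\Sigma)$.
\end{proof}

\section{What about the genus?}\label{sec:genus}

Theorem~\ref{thm:complexity} distinguishes any two surfaces of positive complexity that have the same genus, or the same number of punctures, and are not homeomorphic. It says nothing about two surfaces of equal complexity. The test factor $P_0$ fits equally well into a one-holed torus and a four-holed sphere, so weights cannot detect the genus. For measure equivalence, Kida obtained a complete classification by reconstructing the whole curve complex \cite{Kid2}. We have recovered only its dimension.

\begin{quest}
Suppose that $\LL(\Mod(\Sigma))\cong\LL(\Mod(\Sigma'))$. Must the curve graphs of $\Sigma$ and $\Sigma'$ be isomorphic?
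\end{quest}

\end{document}
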